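# Traces of powers of random matrices over the integers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be an $n\times n$ matrix with i.i.d. bounded integer entries of mean zero, for example random signs. We prove a local limit theorem for the integer vector $(\operatorname{tr}A,\dots,\operatorname{tr}A^d)$. For $d=o((n/\log n)^{2/5})$, this vector is close in total variation to a discrete Gaussian on the set of vectors obeying the necessary congruences. This is a Diaconis–Shahshahani theorem at the real place and at all primes simultaneously. The exponent $2/5$ is optimal: the distance tends to $1$ when $d/n^{2/5}\to\infty$. The arithmetic part of the result holds for all $d\le n^{1/2-\epsilon}$.

The main step shows that the lattice generated by the Krylov vectors $x,xB,xB^2,\dots$ of a random integer matrix has no unexpected arithmetic structure.

## 1. Introduction

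For a Haar random unitary matrix $M$ of size $n$, the traces $\operatorname{tr}M,\dots,\operatorname{tr}M^d$ become independent Gaussians as $n\to\infty$. This theorem of Diaconis and Shahshahani [DS94] was made quantitative by Johansson [Joh97]. Johansson and Lambert [JL21] showed that it holds in total variation for $d$ almost as large as $\sqrt n$.

There is a parallel non-archimedean theory. Gorodetsky and Rodgers [GR21] proved equidistribution of traces in the finite classical groups. Pirani [Pir24] treated Haar measure on the compact $p$-adic groups for odd $p$. In $GL_n(\mathbb Z_p)$, he showed that the first $cn$ traces equidistribute subject only to the congruences
$$\operatorname{tr}M^k\equiv \operatorname{tr}M^{k/p}\pmod{p^{v_p(k)}}\qquad(p\mid k).\tag{1.1}$$

An integer matrix is both a real matrix and a $p$-adic matrix for every $p$. We ask whether the real and $p$-adic laws together determine the exact distribution of its traces. For a matrix of random signs there is no Haar measure to use, and the entries have no higher $p$-adic digits to vary.

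For i.i.d. entries and fixed $d$, Gaussian limits in distribution are known [RS06, NP10, BCG22]. Universality of $p$-adic root statistics is also known [She26]. These results do not resolve individual values of the traces. The closest results that do are the local limit theorems for subgraph counts, from Gilmer–Kopparty [GK16] to the joint theorem of Sah–Sawhney–Zhu [SSZ24]. They concern boundedly many polynomials of bounded degree. Here the number of polynomials and their degrees both grow as a power of $n$.

Let $\xi$ be a bounded integer-valued random variable with mean $0$ and variance $\sigma^2>0$. After rescaling, we assume that its values have greatest common divisor $1$. Let $a_0$ be one of these values, and let $h$ be the greatest common divisor of their differences. Thus $h=2$ for a random sign. Let $A$ be an $n\times n$ matrix of independent copies of $\xi$, and put
$$\nu=\sigma\sqrt n,\qquad \mathrm{TR}_d=(\operatorname{tr}A,\dots,\operatorname{tr}A^d),\qquad h_1=h,\qquad h_k=h^{k-1}\quad(k\ge2).$$

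**Definition 1.1.** A vector $t\in\mathbb Z^d$ is *admissible* if the coefficients of $\exp(-\sum_k t_kz^k/k)=1+c_1z+c_2z^2+\cdots$ satisfy $c_1\in-na_0+h\mathbb Z$ and $c_k\in h_k\mathbb Z$ for $2\le k\le d$.

The vector $\mathrm{TR}_d$ is always admissible, because its $c_k$ are the coefficients of $\det(1-zA)$ and every $k\times k$ minor of $A$ is divisible by $h^{k-1}$. For $h=1$, admissibility amounts to (1.1) for all primes. Define
$$G_d(t)=\prod_{k=1}^d\frac{k\,h_k}{\sqrt{2\pi k}\,\nu^k}\exp\Big(-\frac{(t_k\nu^{-k}-1_{2\mid k})^2}{2k}\Big),\qquad
\mathcal D(n,d)=\frac12\sum_{t\text{ admissible}}\big|\Pr[\mathrm{TR}_d=t]-G_d(t)\big|.$$

**Theorem 1.2.** *For every $\epsilon>0$ and $1\le d\le n^{2/5}$,*
$$\mathcal D(n,d)=O_{\xi,\epsilon}\Big(\frac{d^{5/4}}{\sqrt n}+\frac{d^{5/2}\log n}{n}+\frac{d\,n^{\epsilon}}{\sqrt n}\Big).$$
*In particular, $\mathcal D(n,d)\to0$ if $d=o((n/\log n)^{2/5})$.*

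**Theorem 1.3.** *If $d/n^{2/5}\to\infty$, then $\mathcal D(n,d)\to1$.*

For $h=1$, the mass $G_d(t)$ is a Gaussian density multiplied by $d!=\prod_p|d!|_p^{-1}$. The factor $|d!|_p^{-1}$ is the density of the uniform law on the solutions of (1.1) in $\mathbb Z_p^d$, which is the limit law of [Pir24]. So Theorem 1.2 expresses the law of $\mathrm{TR}_d$ as a product of local densities.

The obstruction in Theorem 1.3 is archimedean. Proposition 5.1 gives a conditional local limit theorem for all $d\le n^{1/2-\epsilon}$. To state one consequence, define integers $N_k$ by $\det(1-zA)=\prod_k(1-z^k)^{N_k}$, so that $\operatorname{tr}A^j=\sum_{k\mid j}kN_k$.

**Theorem 1.4.** *Let $h=1$ and $d\le n^{1/2-\epsilon}$. For any positive integers $M_1,\dots,M_d$, the total variation distance of $(N_k\bmod M_k)_{k\le d}$ from the uniform distribution is*
$$O_{\xi,\epsilon}\Big(n^{-\epsilon/2}+\frac{M_1}{\sqrt n}+\Big(\sum_{k=2}^d\frac{M_k^2}{\nu^{2k-2}}\Big)^{1/2}\Big).$$

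**Remark 1.5.**

1. The natural size of $N_k$ is $\nu^k/\sqrt k$. Theorem 1.4 therefore covers all but $O(\log n)$ of the digits of each $N_k$.
2. A factor $(\log n)^{2/5}$ separates the ranges of Theorems 1.2 and 1.3, and we do not close this gap. We do not treat entries of nonzero mean, and we do not reach the linear range that [Pir24] obtains for Haar measure.

The characteristic polynomial is an affine function of the last column of $A$. Its linear part is given by the Krylov vectors $x,xB,xB^2,\dots$, where $x$ comes from the last row and $B$ is the upper left block. A local limit theorem for this column requires the Krylov lattice to be arithmetically unstructured, and we prove this by induction. If the first $r$ vectors are unstructured, a local bound applies to every column of $B$. It dominates the law of the first $r+1$ vectors, up to a small exponential factor, by that of a rounded Gaussian process. For that process, structure is exponentially unlikely. This settles the fine scales, and Stein's method settles the coarse ones.

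Several ingredients have antecedents. Conditioning on the earlier iterates is Bolthausen's technique for Gaussian matrices [Bol14]. Our notion of an unstructured lattice is modelled on the least common denominator of Rudelson–Vershynin [RV09], and Fourier inversion on lattices of growing rank appears in [KLP17]. The reduction of walks to shapes follows the diagram method of [FS10]. We use Stein's method in Barbour's generator form [Bar90]; see [DöS11] for traces on compact groups and [LNP15] for Hilbert–Schmidt estimates along the Ornstein–Uhlenbeck flow.

Section 2 collects standard facts, and Section 3 proves moment estimates. Section 4 studies the Krylov lattice. Theorems 1.2 and 1.4 are proved in Section 5, and Theorem 1.3 in Section 6.

## 2. Preliminary background

### 2.1 Notation

We take $n$ large and, except in §2.3, assume $2\le d\le n^{1/2-\epsilon}$. Constants may depend on $\xi$, on $\epsilon$ and on other fixed parameters. Put
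$$X=A/\nu,\qquad \omega=\frac d{\sqrt n},\qquad \rho=n^{\epsilon/4}\sqrt{\frac dn},\qquad \omega_1=\sqrt n\,\rho^2=n^{\epsilon/2}\omega\le n^{-\epsilon/2}.$$
Fix $K\ge1$ with $|X_{ij}|\le K/\sqrt n$. We write $|\cdot|$ for the Euclidean norm of vectors, matrices and tensors, and $\|v\|_{\mathbb T}$ for the distance from $v$ to the nearest integer point. An event holds *with overwhelming probability* if it fails with probability $O(n^{-C})$ for every fixed $C$.

### 2.2 Gaussian measures

Let $F(w)=\mathbb Ef(w+W)$, where $|f|\le1$ and $W\sim\mathcal N(0,D)$ with $D\succeq\tau I$. Bessel's inequality for Hermite polynomials gives
$$|D^{1/2}\nabla F|\le1,\qquad |\nabla^jF|\le\sqrt{j!}\,\tau^{-j/2}.\tag{2.1}$$
Pinsker's inequality gives
$$d_{TV}\big(\mathcal N(a,\Sigma),\mathcal N(a',\Sigma')\big)\ll|\Sigma^{-1/2}(a-a')|+|\Sigma^{-1/2}\Sigma'\Sigma^{-1/2}-I|.\tag{2.2}$$
An $L$-Lipschitz function of a standard Gaussian vector exceeds its mean by $u$ with probability at most $e^{-u^2/2L^2}$. A standard Gaussian matrix with at most $n$ rows and columns has operator norm at most $4\sqrt n$, except with probability $e^{-2n}$.

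### 2.3 Admissible vectors and boxes

Rescale an admissible vector by $\ell_k=t_k/(k\nu^k)$. By Newton's identities, once $\ell_1,\dots,\ell_{k-1}$ are given, the admissible values of $\ell_k$ form a progression with difference $\delta_k=h_k\nu^{-k}$. Hence the boxes with sides $\delta_1,\dots,\delta_d$ centred at the rescaled admissible vectors tile $\mathbb R^d$.

From now on $\ell_k=\operatorname{tr}X^k/k$, and $U$ is independent of $A$ and uniform on $\prod_k[-\delta_k/2,\delta_k/2)$. Let $\gamma=\bigotimes_{k\le d}\mathcal N(1_{2\mid k}/k,\,1/k)$. Then $G_d(t)$ is the volume of the box of $t$ times the density of $\gamma$ at its centre.

The log-densities at a point $w$ and at the centre of its box differ by at most $\sum_kk\delta_k(|w_k|+1+\delta_k)$. Integrating against $\gamma$ gives, uniformly in $d\ge1$,
$$\sum_t|G_d(t)-\gamma(\text{box of }t)|\ll n^{-1/2}.\tag{2.3}$$
Thus, up to $O(n^{-1/2})$, $\mathcal D(n,d)$ is the total variation distance between the box containing $\ell$ and the box containing a sample of $\gamma$. That distance is nondecreasing in $d$ and is at most $d_{TV}(\ell+U,\gamma)$.

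The classical local limit theorem for i.i.d. lattice variables [Pet75, Ch. VII] gives
$$d_{TV}(\ell_1+U_1,\mathcal N(0,1))\ll n^{-1/2}.\tag{2.4}$$
This settles the case $d=1$.

## 3. Preliminary results

### 3.1 Systems of walks

Fix $r$. A *system* is an ordered $r$-tuple of walks on $\{1,\dots,n\}$ with lengths in $[1,d]$. Edges are directed and loops are allowed. A system is *proper* if no edge is used exactly once. If it has $N$ steps, of which $N'$ lie on edges used at least three times, its *weight* is $K^{N'}n^{-N/2}$.

The product of the entries of $X$ along all the steps has expectation zero unless the system is proper. The expectation is always bounded by the weight. Both facts remain true, up to a constant, if we split the product into boundedly many factors and centre some of them. In that case the expectation also vanishes when a centred factor shares no edge with the others.

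In a proper system, let $m_v$ be the number of steps entering $v$. The *excess* is $\chi=\sum_v(m_v-2)_+$. A *node* is an endpoint of a walk or a vertex with $m_v\ge3$. Every other visited vertex is entered twice along one edge and left twice along one edge. So the edges split into *chains* running from node to node. A chain is *light* if it is traversed exactly twice. Every other chain is a single edge.

**Lemma 3.1.** *For every $C_*$ there is a constant $\chi_0$ such that the proper systems with $\chi>\chi_0$ have total weight $O(n^{-C_*})$.*

*Proof.* Put $N_0=rd$. A proper system is determined by:

1. the endpoints and lengths of the walks, with at most $n^{3r}$ choices;
2. the other nodes and, for each node, $m_v$ and the number $D_v\le m_v/2$ of chains entering it;
3. the initial node, length and interior vertices of each of the $E=\sum D_v$ chains;
4. for each node, the chains by which it is left at successive visits.

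There are at most $E+r$ nodes. So the initial nodes and lengths in item 3 have at most $(E+r)^E\binom{N_0}{E}\le e^{E+r}N_0^E$ choices. Permuting the chains entering each node shows that every system is counted $\prod D_v!$ times. The choice of an interior vertex is cancelled by the weight of the two steps entering it. Item 4 has at most $\prod(m_v+r)^{m_v+r}$ choices.

A node with $3\le m_v=m\le N_0$ therefore contributes at most
$$C^mn^{1-m/2}m^m\sum_{D\le m/2}\frac{N_0^D}{D!}\le C'^{\,m}n^{1-m/2}\,m^{\lceil m/2\rceil}N_0^{\lfloor m/2\rfloor}\le (C''\omega)^{m-2}.$$
The last step uses $m^{\lceil m/2\rceil}\le m^2N_0^{\lceil m/2\rceil-2}$. An endpoint with $m_v\le2$ contributes $O(1)$, since its label was chosen in item 1. Distributing the excess among the nodes costs a factor $C^{\chi+1}$. Thus the systems of excess $\chi$ have total weight $O(n^{3r}(C\omega)^\chi)$, and $\omega\le n^{-\epsilon}$. ∎

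We may therefore always assume that the excess is bounded. The *shape* of a system is what remains after forgetting the vertex labels and the lengths of the chains. There are boundedly many shapes of bounded excess. If $L_v$ light chains enter $v$, the systems of a given shape have total weight
$$\ll\prod_{v\text{ node}}n^{1-m_v/2}d^{L_v}.\tag{3.1}$$
We gain a factor $1/n$ for each node whose label is prescribed. We gain a factor $d^{-j}$ if the lengths of $j$ light chains are determined by the other lengths.

Call a node a *crossing* if $m_v=4$ and $L_v=2$. We have $L_v\le m_v/2$, and $L_v=0$ when $m_v=3$. Hence, for $m_v\ge3$,
$$n^{1-m_v/2}d^{L_v}\le\begin{cases}\omega^{m_v-2},&v\text{ a crossing},\\ \omega^{m_v-2}/d,&\text{otherwise.}\end{cases}\tag{3.2}$$

A *pair* consists of two walks with the same start and the same end.

**Lemma 3.2.** *Consider systems made of pairs, with lengths restricted so that the length differences within the pairs determine all the lengths. Prescribe the $n_0$ distinct starting vertices. Then each shape has weight $O(\omega^\alpha)$, where*
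$$\alpha=N-2(n_V-n_0)=(N-2n_E)+2(n_E-n_V)+2n_0,$$
*and $n_V,n_E$ are the numbers of vertices and edges.*

*Proof.* We have $\alpha=\sum_{\text{starts}}m_v+\sum_{\text{others}}(m_v-2)$. A start contributes at most $(d/n)^{m_v/2}\le\omega^{m_v}$. The other nodes with $m_v\ge3$ are covered by (3.2).

Each remaining node has $m_v=2$ and is the end of a pair. Its entering chain is the last chain of both walks of this pair and is used by no other walk. The lengths of such chains do not affect the differences, so they are determined by the other lengths. These nodes therefore contribute $1$. ∎

### 3.2 Entries of powers

For $1\le a,b<d$ and $2\le k\le d$, define
$$R_{ij}(z)=\sum_{a=1}^{d-1}(X^a)_{ij}z^a,\qquad S_{ab}=\sum_{i\ne j}\frac{n^{-1}+X_{ji}^2}{2}(X^a)_{ij}(X^b)_{ij},\qquad Y_k=\sum_iX_{ii}(X^{k-1})_{ii}-1_{k=2}.$$

**Lemma 3.3.** *For a fixed integer $p\ge1$ and $|z|=1$, we have $\mathbb E|R_{ij}(z)|^{2p}\ll(d/n)^p$. With overwhelming probability, $\max_{|z|\le1}|R_{ij}(z)|\le\rho$.*

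*Proof.* We count $2p$ walks from $i$ to $j$. The label of $j$ is prescribed and $m_j\ge2p$, so $j$ contributes at most $(d/n)^p$. Every other node contributes at most $1$. For the second claim, Cauchy–Schwarz bounds $\max|R_{ij}|^{2p}$ by $pd$ times the mean of $|R_{ij}|^{2p}$ on the circle. Apply Markov's inequality with $p$ large. ∎

**Lemma 3.4.** *We have $\mathbb E|S-I|^2\ll d^5/n^2+d/n$ and $\mathbb E|Y|^2\ll d/n$.*

*Proof.* Let $S^\circ_{ab}=\frac1n\sum_{i\ne j}(X^a)_{ij}(X^b)_{ij}$. We fix $a$ and apply Lemma 3.2.

For the mean, a pair whose graph is a tree is a simple path taken twice. These pairs contribute $\delta_{ab}(1+O(\omega^2))$, and all others have $\alpha\ge2$. Hence
$$\sum_b|\mathbb ES^\circ_{ab}-\delta_{ab}|\ll\omega^2.\tag{3.3}$$

For the variance we count two pairs sharing an edge. If their graph is a tree, this edge is used four times, so $N-2n_E\ge2$. Otherwise $n_E\ge n_V$. In both cases $\alpha\ge2n_0$. Thus
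$$\sum_b\operatorname{Var}S^\circ_{ab}\ll n^{-2}(n^2\omega^4+n\omega^2)\ll\omega^4.$$
Summing over $a$ gives $\mathbb E|S^\circ-I|^2\ll d\omega^4=d^5/n^2$.

In $S-S^\circ$, regard the centred factor $X_{ji}^2-1/n$ as two steps that close up the two walks. A nonzero term of $\mathbb E|S-S^\circ|^2$ uses each closing edge $(j,i)$ at least three times. All nodes then have $m_v\ge3$. Moreover, $i$ and $j$ are distinct nodes and $i$ is not a crossing. By (3.2), the total is $O(\omega^2/d)=O(d/n)$.

Clearly $\mathbb EY_2^2\ll1/n$. For $k\ge3$, $Y_k$ is a sum over closed walks of length $k$ ending with a loop $(i,i)$. In a proper system this forces $m_i\ge3$. Either $i$ is not a crossing, or the loop is a light chain of known length. In both cases we gain $1/d$. Each term of $\sum_{k\ge3}\mathbb EY_k^2$ has two such nodes, or one with $m_i\ge4$. The total is again $O(\omega^2/d)$. ∎

## 4. The typical Krylov lattice

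Write
$$A=\begin{pmatrix}B&y\\x&A_{nn}\end{pmatrix}.$$
Define row vectors by
$$z_1=x,\qquad hz_{k+1}=z_kB-(z_k\cdot\mathbf 1)\,x.\tag{4.1}$$
They are integral, since all entries of $A$ are congruent modulo $h$. For $r<d$, let $Z_r$ have rows $z_1,\dots,z_r$. Let $P_r$ have rows $xB^{k-1}/\nu^k$ for $k\le r$, and denote its columns by $p_i$. Put $\Gamma_r=P_rP_r^T$.

By induction, $xB^{k-1}-h^{k-1}z_k$ is a combination of $z_1,\dots,z_{k-1}$ with coefficients determined by $Z_{k-1}$. So $P_r$ is a function of $Z_r$, and the two matrices have the same row space.

### 4.1 Regularity

Let $c_0$ be half the smallest atom of $\xi$. Let $\vartheta>0$ be a small constant, to be chosen in §4.3.

**Definition 4.1.** The matrix $Z_r$ is *regular* if:

1. every value of $\xi$ occurs at least $c_0n$ times in $x$;
2. $\|\Gamma_r-I\|_{op}\le1/2$;
3. $|p_i|\le\rho$ for all $i$;
4. $|\sum_ip_i^{\otimes k}|^2\le\vartheta n^{1-k/2}$ for $k=3,4$.

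If $Z_{r+1}$ is regular, then so is $Z_r$. Let $z_k^\perp$ be the Gram–Schmidt vectors of a regular $Z_r$. Condition 2 gives
$$\tfrac12\le|z_k^\perp|\,h^{k-1}\nu^{-k}\le2.\tag{4.2}$$

**Lemma 4.2.** *$Z_{d-1}$ is regular with probability $1-O(\omega)$.*

*Proof.* Condition 1 holds with overwhelming probability by Hoeffding's inequality. The $k$-th coordinate of $p_i$ is a sum over walks of length $k$ from the vertex $n$ to $i$ that never return to $n$. So the proof of Lemma 3.3 gives condition 3.

The proof of (3.3) gives $\|\mathbb E\Gamma-I\|_{op}\ll\omega^2$, where $\Gamma=\Gamma_{d-1}$. Expand $\mathbb E\operatorname{tr}(\Gamma-\mathbb E\Gamma)^{2p}$ and fix the first index, so that Lemma 3.2 applies. Each of the $2p$ pairs must share an edge with another pair. It must therefore enter a vertex with $m_v\ge3$: otherwise, tracing backwards from its end, its two walks coincide and exhaust their edges. Hence $\alpha\ge2p/3$, and the expectation is $O(d\omega^{2p/3})$. Taking $p$ large gives condition 2 with overwhelming probability.

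To estimate $\mathbb E|\sum_ip_i^{\otimes k}|^2$, we count $k$ walks to $i$ and $k$ walks to $i'$ with matching lengths. The vertex $n$ contributes $1$, and all other nodes have $m_v\ge3$.

Let $k=3$. If $i=i'$, then $m_i\ge6$. If $i\ne i'$, then $m_i\ne4$, because $m_i-3$ steps leave $i$. In both cases $i$ is not a crossing and $\chi\ge2$. The total is $O(\omega^2/d)=O(\omega n^{-1/2})$.

Let $k=4$. If $i=i'$, then $m_i\ge8$ and this node contributes at most $d^4/n^3$. If $i\ne i'$, then $\chi\ge4$ and we gain $d^{-2}$. Indeed, this follows from (3.2) if neither vertex is a crossing. If, say, $i$ is a crossing, its two chains are used only as last chains of the walks to $i$. Their lengths are then determined by the matching condition. The total is $O(\omega^4/d^2)=O(\omega^2/n)$.

Markov's inequality now gives condition 4. ∎

### 4.2 A local upper bound

Let $C_0$ be a large constant depending only on $\xi$, to be chosen in §4.3.

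**Definition 4.3.** The matrix $Z_r$ is *unstructured* if the following holds for both $H=\sqrt d\log n$ and $H=d\log n$. Every $v$ in the real row space of $Z_r$ with $\|v\|_{\mathbb T}\le H$ lies within distance $C_0H$ of the lattice generated by the rows.

For a regular $Z_r$, let $Q=\Gamma_r^{-1/2}P_r$, with columns $q_i$, and put $\bar q=\sum_i|q_i|^2q_i$. Then
$$QQ^T=I,\qquad |q_i|\le2\rho,\qquad |\bar q|^2\le\sum_i|q_i|^4\le4\omega_1^2.\tag{4.3}$$
Put $\Delta=(h/\sigma)^r\det(Z_rZ_r^T)^{-1/2}$ and $\kappa=\mathbb E\xi^3/\sigma^3$. Let $\varphi$ be the standard Gaussian density on $\mathbb R^r$.

**Lemma 4.4.** *Fix a regular, unstructured $Z_r$. Let $\beta$ be a column of $n-1$ independent copies of $\xi$. For $|\lambda|\le2\sqrt n\rho$ and $v_i=q_i\cdot\lambda$,*
$$\Pr[Q\beta/\sigma=\lambda]\le\Delta\,\varphi(\lambda)\,e^{\mathcal E(\lambda)},\qquad \mathcal E(\lambda)=\frac\kappa6\sum_iv_i^3+C\Big(\sum_iv_i^4+|\lambda\cdot\bar q|+\omega_1^2\Big),$$
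*where $C$ does not depend on $\vartheta$.*

*Proof.* Note that $|v_i|\le4\omega_1$. Put $\psi(u)=\log\mathbb Ee^{u\xi/\sigma}$, and tilt the law of $\beta_i$ by $e^{v_i\beta_i/\sigma-\psi(v_i)}$. The required probability is the tilted probability multiplied by
$$\exp\Big(\sum\psi(v_i)-|\lambda|^2\Big)=\exp\Big(-\frac{|\lambda|^2}2+\frac\kappa6\sum v_i^3+O\Big(\sum v_i^4\Big)\Big).$$
The tilted covariance is $\Sigma=\sum\psi''(v_i)q_iq_i^T$. We have $|\Sigma-I|^2\ll\sum v_i^2|q_i|^2\ll\omega_1^2$, and so $\log\det\Sigma=\kappa\,\lambda\cdot\bar q+O(\omega_1^2)$.

Let $\phi_i$ be the tilted characteristic function of $\beta_i/\sigma$. The vector $Z_r\beta$ lies in a fixed coset of $h\mathbb Z^r$. Fourier inversion therefore bounds the tilted probability by
$$\frac{\Delta}{(2\pi)^r}\int\prod_i|\phi_i(t\cdot q_i)|\,dt,$$
where $w=\frac h{2\pi\sigma}tQ$ ranges over the Voronoi cell of $0$ in the row lattice. The tilted atoms are bounded below. So, by the definition of $h$, the integrand is at most $e^{-c\|w\|_{\mathbb T}^2}$. We split the domain into three parts.

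- If $|w|>C_0d\log n$, the integrand is at most $e^{-cd^2\log^2n}$. By (4.2), the whole domain has volume $n^{O(d^2)}$.
- If $C_0\sqrt d\log n<|w|\le C_0d\log n$, the integrand is at most $e^{-cd\log^2n}$. This part has volume $n^{O(d)}$.
- On the rest, $|t|\ll\sqrt d\log n$.

The first two parts are negligible. On the third, Taylor's formula for $|\phi_i|^2$ bounds the integrand by $\exp(-t\Sigma t^T/2+J)$, where $J=C\sum(t\cdot q_i)^4$.

For $t\sim\mathcal N(0,\Sigma^{-1})$ we have $\mathbb EJ\ll\omega_1^2$ by (4.3). The function $J^{1/4}$ is a norm bounded by $C\sqrt\rho\,|t|$, so $\Pr[J>u]\le e^{-c\sqrt u/\rho}$ for $u\ge1$. On the third part, $\rho\sqrt J\ll\rho^2d\log^2n=o(1)$. For the values $u\ge1$ that occur there, the tail bound is thus at most $e^{-2u-c/(2\rho)}$. Hence the integral over this part is at most $(2\pi)^{r/2}(\det\Sigma)^{-1/2}(1+O(\omega_1^2))$. ∎

### 4.3 One step from $r$ to $r+1$

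**Theorem 4.5.** *With probability $1-O(\omega)$, the matrix $Z_{d-1}$ is regular and unstructured.*

*Proof.* The number $1$ is an integer combination of values of $\xi$. So condition 1 of regularity gives
$$|tx|\ll\|tx\|_{\mathbb T}\qquad(|t|\le1/2).\tag{4.4}$$
Thus a regular $Z_1$ is unstructured. Call a possible value of $Z_{r+1}$ *bad* if it is regular and not unstructured, while its first $r$ rows are unstructured. By Lemma 4.2, it suffices to show that $Z_{r+1}$ is bad with probability at most $e^{-cn}$.

*Step 1: the probability of a bad value.* By (4.1), prescribing $Z_{r+1}$ means prescribing $x$ and the vectors $Z_r\beta_j$, where $\beta_j$ runs over the columns of $B$. For a fixed value of $Z_{r+1}$ these are independent events. With $Q$ formed from $Z_r$, the $j$-th event is
$$Q\beta_j/\sigma=\lambda_j:=\sqrt n\,\Gamma_r^{-1/2}\big(p_j(2),\dots,p_j(r+1)\big).$$
Regularity gives $|\lambda_j|\le2\sqrt n\rho$ and $\sum_j\lambda_j\lambda_j^T\preceq3nI$. In particular, $\sum_j|\lambda_j\cdot\bar q|\ll n\omega_1$. For $k=3,4$, it also gives
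$$\Big|\sum_{i,j}(q_i\cdot\lambda_j)^k\Big|\le\Big|\sum_iq_i^{\otimes k}\Big|\,\Big|\sum_j\lambda_j^{\otimes k}\Big|\le16\vartheta n.$$
By Lemma 4.4, the bad value has probability at most
$$e^{C\vartheta n+o(n)}\Pr[x=z_1]\prod_j\Delta\varphi(\lambda_j).\tag{4.5}$$

*Step 2: a comparison process.* For $k\ge2$ put $e_k=z_{k-1}^\perp B/h$ and $s_k=\sigma|z_{k-1}^\perp|/h$, and let $e_1=z_1$. By (4.1), $e_k=z_k-\mu_k$, where $\mu_k$ is a function of $Z_{k-1}$ lying in its row space. By (4.2), $s_k\asymp(\nu/h)^{k-1}$. Writing $\varphi_s$ for the density of $\mathcal N(0,s^2)$, we have
$$\Delta\varphi(\lambda_j)=\prod_{k=2}^{r+1}\varphi_{s_k}\big(z_k(j)-\mu_k(j)\big).$$

Define a new process as follows. Sample $z_1$ with the law of $x$, and take independent standard Gaussian vectors $g_2,g_3,\dots$. If $(z_1,\dots,z_{k-1})$ is a regular possible value of $Z_{k-1}$, let $z_k$ be the integer vector nearest to $\mu_k+s_kg_k$, and put $e_k=z_k-\mu_k$. Otherwise stop.

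We have $\int_{-1/2}^{1/2}\varphi_s(u+w)\,dw\ge e^{-1/(8s^2)}\varphi_s(u)$ and $n\sum_ks_k^{-2}=O(1)$. So (4.5) is at most $e^{C\vartheta n+o(n)}$ times the probability of the same value in the new process. Choose $\vartheta$ with $e^{C\vartheta}<5/4$. It remains to show that the new process reaches a bad value with probability at most $(3/4)^ne^{o(n)}$.

*Step 3: discretization.* We may assume that the matrix with rows $g_k$ has operator norm at most $4\sqrt n$. Suppose that $v$ violates Definition 4.3. The $e_k$ are obtained from the $z_k$ by a unitriangular change of basis. After subtracting a lattice vector, we may therefore write
$$v=\sum_kt_ke_k,\qquad |t_k|\le\tfrac12,\qquad \|v\|_{\mathbb T}\le H,\qquad |v|>C_0H.$$
Put $\tau_k=t_ks_k$. Let $l$ be the largest $k\ge2$ with $|\tau_k|>1$, or $l=1$ if there is none. For $k>l$ we have $|t_ke_k-\tau_kg_k|\le\sqrt n/s_k$, and these errors sum to $O(1)$.

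Round the $t_k$ with $k\le l$ and the $\tau_k$ with $k>l$ towards zero to multiples of $n^{-2d}$. This gives a vector
$$v'=\sum_{k\le l}t_k'e_k+\sum_{k>l}\tau_k'g_k,\qquad \|v'\|_{\mathbb T}\le2H,\qquad |v'|>(C_0-1)H,$$
with $|t_l'|s_l\ge1/2$ if $l\ge2$. There are $n^{O(d^2)}=e^{o(n)}$ choices for $l$ and the rounded coefficients. Fix one choice.

*Step 4: the case $l\ge2$.* Condition on $z_1$ and on all $g_k$ with $k\ne l$. The coordinates of $v'$ become independent. Each has the form $t\zeta+b$, where $t=t_l'$, $b$ is fixed, and $\zeta$ is a rounded Gaussian with standard deviation parameter $s=s_l\ge1/(2|t|)$.

Let $u=\lceil1/(4|t|)\rceil$. Then $|tu|\in[1/4,1/2]$ and $u\le s$. The set $\{z\in\mathbb Z:\|tz+b\|_{\mathbb T}<1/8\}$ is disjoint from its translate by $u$. Also $d_{TV}(\zeta,\zeta+u)\le1/2$. So this set has probability at most $3/4$.

The inequality $\|v'\|_{\mathbb T}\le2H$ requires all but $256H^2=o(n)$ coordinates to lie within $1/8$ of an integer. This has probability at most $(3/4)^ne^{o(n)}$.

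*Step 5: the case $l=1$.* Given $z_1$, the coordinates of $v'$ are independent Gaussians of standard deviation $|\tau'|$. At least half of them must lie within $4H/\sqrt n$ of an integer. If $|\tau'|>256H/\sqrt n$, each does so with probability at most $8Hn^{-1/2}(1+1/|\tau'|)\le1/16$. The total probability is then at most $2^{-(n-1)}$.

If $|\tau'|\le256H/\sqrt n$, then $|\sum\tau_k'g_k|\ll H$, and hence $\|t_1'x\|_{\mathbb T}\ll H$. By (4.4), $|v'|\ll H$. This is impossible when $C_0$ is large enough. ∎

## 5. Traces and characteristic polynomial

A star denotes coordinates $2,\dots,d$, as in $\ell^*$, $U^*$ and $\gamma^*$. Let $\mathcal F$ be generated by the entries of $A$ outside $y$. Both $\ell_1$ and $Z_{d-1}$ are $\mathcal F$-measurable. We use the notation of Section 4 with $r=d-1$.

### 5.1 Distribution given all but one column

**Proposition 5.1.** *Let $\ell'=(\operatorname{tr}(B/\nu)^k/k)_{k=2}^d$. Whenever $Z_{d-1}$ is regular and unstructured, the law of $\ell^*+U^*$ given $\mathcal F$ is within $O(\omega_1)$ of $\mathcal N(\ell',\Gamma/n)$ in total variation.*

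*Proof.* Taking a Schur complement gives
$$\det(1-zX)=\det(1-zB/\nu)\,(1-b(z)),\qquad b(z)=X_{nn}z+\sum_{k\ge2}\frac{xB^{k-2}y}{\nu^k}z^k.$$
We discard powers of $z$ above $d$. Put $\lambda=Qy/\sigma$. Then $b=(b_2,\dots,b_d)=\Gamma^{1/2}\lambda/\sqrt n$ and $\ell^*=\ell'+\Lambda(b)$, where $\Lambda(b)$ lists coefficients $2,\dots,d$ of $-\log(1-b(z))$. The map $\Lambda$ is a triangular bijection with Jacobian $1$. Let $\hat b\sim\mathcal N(0,\Gamma/n)$, with density $f$.

*Replacing $b$ by $\hat b$.* By Hoeffding's inequality, $|\lambda|\le2\sqrt n\rho$ with overwhelming probability. Since
$$\det(Z_{d-1}Z_{d-1}^T)^{1/2}=(\det\Gamma)^{1/2}\prod_{k<d}\nu^kh^{1-k},$$
we have $\Delta\varphi(\lambda)=f(b)\prod_{k\ge2}\delta_k$. The boxes are disjoint. So Lemma 4.4 shows that the density of $\ell^*+U^*$ at its realized value is at most $f(b)e^{\mathcal E(\lambda)}$.

The density of $\ell'+\Lambda(\hat b)$ at the same point is $f(\tilde b)$, where
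$$1-\tilde b(z)=(1-b(z))\exp\Big(-\sum_{k\ge2}U_kz^k\Big).$$
As $\sum_{k\ge2}\delta_k\ll1/n$ and $|b|\ll\rho$, Young's inequality gives $|\tilde b-b|\ll1/n$. Hence $f(\tilde b)=f(b)e^{O(\rho)}$. For densities $f_1,f_2$ one has $d_{TV}=\int f_1(1-f_2/f_1)_+$. Therefore
$$d_{TV}\big(\ell^*+U^*,\ \ell'+\Lambda(\hat b)\big)\ll\rho+\mathbb E|\mathcal E(\lambda)|.$$

We claim that this is $O(\omega_1)$. We have $\rho\le\omega_1$, and (4.3) bounds both $\mathbb E\sum v_i^4$ and $\mathbb E(\lambda\cdot\bar q)^2$ by $O(\omega_1^2)$. For the cubic term write $v=\Pi y/\sigma$, with $\Pi=Q^TQ$. Both $|\Pi_{ij}|$ and $\sum_j\Pi_{ij}^2$ are at most $4\rho^2$. Thus $\mathbb E\sum v_i^3=\kappa\sum\Pi_{ij}^3\ll\omega_1^2$. Resampling $y_j$ changes $\sum v_i^3$ by
$$O\Big(\Big|\sum_i\Pi_{ij}v_i^2\Big|+\sum_i\Pi_{ij}^2|v_i|+\rho^4\Big).$$
The squares of these changes sum to $O(\sum v_i^4+\rho^4|v|^2+n\rho^8)$. The Efron–Stein inequality gives $\operatorname{Var}\sum v_i^3\ll\omega_1^2$, which proves the claim.

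*Removing $\Lambda$.* Put $\Theta=\Lambda(\hat b)-\hat b$. The relative entropy of $\Lambda(\hat b)$ with respect to $\hat b$ equals
$$n\,\mathbb E[\hat b^T\Gamma^{-1}\Theta]+\tfrac n2\,\mathbb E[\Theta^T\Gamma^{-1}\Theta].$$
By Gaussian integration by parts, the first term is $\mathbb E\operatorname{div}\Theta$. It vanishes because $\Theta_k$ depends only on earlier coordinates.

The vector $\Theta$ consists of coefficients of $\sum_{j=2}^d\hat b(z)^j/j$. On the unit circle, $\mathbb E|\hat b(z)|^{2j}\le(Cjd/n)^j$. Parseval's identity gives
$$(\mathbb E|\Theta|^2)^{1/2}\le\sum_{j=2}^d(Cjd/n)^{j/2}\ll d/n.$$
So the relative entropy is $O(\omega^2)$, and Pinsker's inequality completes the proof. ∎

*Proof of Theorem 1.4.* Add integers $u_k\in[0,M_k)$ to $N_k$ for $2\le k\le d$. This preserves admissibility, and it translates $\ell^*$ by the vector with coordinates $w_j=j^{-1}\nu^{-j}\sum_{k\mid j,\,k\ge2}ku_k$. Grouping the terms by $j/k$ gives
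$$|w|\le2\Big(\sum_{k\ge2}M_k^2\nu^{-2k}\Big)^{1/2}.$$
On the event of Theorem 4.5, Proposition 5.1 and (2.2) show that the conditional law of $(N_2,\dots,N_d)$ changes by $O(\omega_1+\sqrt n|w|)$. Averaging over $u$, the residues are conditionally uniform up to the stated error. Finally, $N_1$ is $\mathcal F$-measurable. By (2.4) and the same argument, it is uniform modulo $M_1$ up to $O(M_1/\sqrt n)$. ∎

### 5.2 Distribution after smoothing

Let $D_s=\operatorname{diag}\big((e^{2ks}-1)/k\big)_{k=2}^d$, so that $D_s\succeq(e^{2s}-1)I$.

**Proposition 5.2.** *Let $n^{-2}\le s_0\le n^{-1}$, and let $W\sim\mathcal N(0,D_{s_0})$ be independent of $A$. The total variation distance between $(\ell_1,\ell^*+W)$ and $\operatorname{law}(\ell_1)\otimes\gamma^*$ is*
$$O\Big(\Big(\frac{d^{5/2}}n+\sqrt{\frac dn}\Big)\log n+\frac{d^2}{n^2s_0}\Big).$$

*Proof.* Put $\bar\ell_k=\ell_k-1_{2\mid k}/k$ for $2\le k\le d$. Take a test function $|f|\le1$ on $\mathbb R^{d-1}$. It may also depend on $\ell_1$, because we shall vary only off-diagonal entries. Let
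$$F_s(w)=\mathbb Ef\big((e^{-ks}(w_k+W_k^{(s)}))_k\big),\qquad W^{(s)}\sim\mathcal N(0,D_s).$$
Then $\partial_sF_s=\mathcal LF_s$, where $\mathcal L=\sum_k(\partial_k^2-kw_k\partial_k)$. As $s\to\infty$, $F_s$ tends to the mean of $f$ under $\bigotimes_k\mathcal N(0,1/k)$.

Fix $s$ and $i\ne j$, and regard $F_s(\bar\ell)$ as a function $\Phi$ of $X_{ji}$. Averaging over this entry gives
$$\mathbb E[X_{ji}\Phi']=\mathbb E\Big[\frac{n^{-1}+X_{ji}^2}2\,\Phi''\Big]+O\Big(n^{-2}\max_{|u|\le K/\sqrt n}|\Phi^{(4)}(u)|\Big),\tag{5.1}$$
since the two expectations agree for cubic polynomials.

Adding $u$ to $X_{ji}$ adds $-\log(1-uzR_{ij}(z))$ to $\sum_k\ell_kz^k$, modulo $z^{d+1}$. So the first two derivatives of $\ell_k$ are
$$(X^{k-1})_{ij}\qquad\text{and}\qquad\sum_{a+b=k-2,\ a,b\ge1}(X^a)_{ij}(X^b)_{ij}.$$

With overwhelming probability, the other entries are such that $\max_{|z|\le1}|R_{ij}|\le\rho$ for every possible value of $X_{ji}$. On this event, for $m\le4$, the $m$-th derivative of $\ell^*$ has norm $O(\|R_{ij}\|_8^m)$ throughout the interval in (5.1). Here $\|\cdot\|_8$ is the $L^8$ norm on the circle, and $\mathbb E\|R_{ij}\|_8^4\ll(d/n)^2$. Off this event, both expectations in (5.1) are negligible by Cauchy–Schwarz and Lemma 3.3.

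Now sum (5.1) over $i\ne j$. Use (2.1) and the identity $\sum_{i\ne j}X_{ji}(X^{k-1})_{ij}=k\ell_k-1_{k=2}-Y_k$. With $V_k=\sum_{a+b=k-2}(S-I)_{ab}$, we obtain
$$-\mathbb E\mathcal LF_s(\bar\ell)=\mathbb E\Big[\sum_{k,l}(S-I)_{k-1,l-1}\partial_k\partial_lF_s+(V+Y)\cdot\nabla F_s\Big]+O\Big(\frac{d^2}{n^2}\sum_{m=1}^4(e^{2s}-1)^{-m/2}\Big).$$

We have $V_k^2\le k\sum_{a+b=k-2}(S-I)_{ab}^2$ and $e^{2ks}-1\ge k^2(e^s-1)^2$. Hence $|D_s^{-1/2}V|\le|S-I|/(e^s-1)$. By (2.1), the expression in brackets is
$$O\Big(\frac{|S-I|}{e^s-1}+\frac{|Y|}{\sqrt{e^{2s}-1}}\Big).$$

Integrate over $s\ge s_0$ and apply Lemma 3.4. This compares $(e^{-ks_0}(\bar\ell_k+W_k))_k$ with $\bigotimes_k\mathcal N(0,1/k)$, jointly with $\ell_1$ and with the stated error. By (2.2), removing the factors $e^{-ks_0}$ costs only $O(d^{3/2}s_0)$. ∎

### 5.3 Joint distribution of traces

*Proof of Theorem 1.2.* We may assume $\epsilon\le1/10$ and $d\ge2$. Take $s_0=d^{3/4}n^{-3/2}$, and compare in turn
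$$(\ell_1,\ell^*+U^*),\qquad(\ell_1,\ell^*+U^*+W),\qquad(\ell_1,\ell^*+W),\qquad\operatorname{law}(\ell_1)\otimes\gamma^*.$$

For the first comparison, condition on $\mathcal F$ and apply Theorem 4.5 and Proposition 5.1. Since $D_{s_0}\preceq4s_0I$, (2.2) bounds the distance by $O(\omega_1+ns_0\sqrt d)$.

For the second, $U^*$ has mean zero and $|U^*|\ll1/n$. Taylor's formula and (2.1) bound the distance by $O(1/(n^2s_0))$.

The third comparison is Proposition 5.2. Our choice of $s_0$ gives
$$ns_0\sqrt d=\frac{d^2}{n^2s_0}=\frac{d^{5/4}}{\sqrt n}.$$
Adding $U_1$ and using (2.4), we conclude that
$$d_{TV}(\ell+U,\gamma)\ll\frac{d^{5/4}}{\sqrt n}+\frac{d^{5/2}\log n}n+\omega_1.$$
The theorem follows from §2.3. ∎

## 6. Failure of the approximation beyond $n^{2/5}$

*Proof of Theorem 1.3.* By the monotonicity noted in §2.3, we may assume $d\le n^{9/20}$. Put $T_k=k\ell_k$ and
$$\Psi=\sum_{d/8<a\le d/4<b\le3d/8}T_aT_bT_{a+b}.$$
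The ranges of $a$, $b$ and $a+b$ are disjoint. Under $\gamma$, the $T_k$ are independent with means $O(1)$ and variances $k$, so $\mathbb E_\gamma\Psi^2\ll d^5$. The same holds after moving to the centres of the boxes, since this changes the relevant $T_k$ by $O(n^{-10})$.

For our matrix, $\mathbb E\Psi^j$ with $j=1,2$ is a sum over $3j$ closed walks. They are grouped in triples, each with two short walks and one long walk. There are two cases.

*Some walk has $m_v=2$ at all its vertices.* Such a walk runs around a simple cycle either twice, or once together with exactly one other walk of the same length. For a given length $k$, the weights of these two configurations are at most $1$ and $k$. The walks that meet a vertex with $m_v\ge3$ can be rotated to start at such a vertex, at a cost of $d$ each. By (3.2), they then have total weight $O(1)$.

With unrestricted lengths, the total would thus be $O(d^{3j})$. However, the length of our walk is determined by the other two in its triple, and these lie off its cycle. So this case contributes $O(d^{3j-1})$.

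*Every walk meets a vertex with $m_v\ge3$.* Rotate all the walks, at a cost of $d^{3j}$. Systems with $\chi>2j$ contribute $O(d^{3j}\omega^{2j+1})$. A shape contributes $O(d^{3j-1})$ if some node is not a crossing, or if the length relation in some triple is a nontrivial condition on the chain lengths.

In the remaining shapes there are $\chi\le2j$ chains, all light, and the length relations hold identically. Each chain is then traversed once by a long walk and once by a short walk of the same triple. There are $2j$ short walks, so each is a single chain. Therefore each triple is a figure eight: two simple cycles meeting in one vertex, together with their concatenation. Different triples are disjoint.

The figure eights contribute to $\mathbb E\Psi$ exactly
$$\mathcal M=\sum_{a,b}ab(a+b)\,\frac{n(n-1)\cdots(n-a-b+2)}{n^{a+b}}\asymp\frac{d^5}n=d^3\omega^2.$$
Disjoint pairs of them contribute at most $\mathcal M^2$ to $\mathbb E\Psi^2$. Hence
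$$\mathbb E\Psi=\mathcal M+O(d^2+d^3\omega^3),\qquad \mathbb E\Psi^2\le\mathcal M^2+O(d^5+d^6\omega^5).$$

We have $d^5/\mathcal M^2\asymp n^2/d^5\to0$ and $\omega\to0$. By Chebyshev's inequality, the event $\Psi>\mathcal M/2$ has probability $1-o(1)$ for the matrix and $o(1)$ for the rounded Gaussian. By (2.3), $\mathcal D(n,d)\to1$. ∎
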